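\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\BigOh}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\theta}{\vartheta}
\numberwithin{equation}{section}

\title{Asymptotic values of Poincar\'e functions and a converse of the
Pommerenke--Levin--Yoccoz inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be a rational function with $\nu$ critical values, and let $f$ be the
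Poincar\'e function at a repelling periodic point with multiplier $\lambda$.
For coprime $p,q$ put $\Lambda=q\log\lambda-2\pi ip$. We prove that $f$ tends to
an attracting or parabolic periodic point along the spiral
$e^{i\theta+t\Lambda}$, for all $\theta$ outside at most $2\nu q$ arcs of total
length at most $C\nu|\Lambda|^2/\log|\lambda|$. The constant $C$ is absolute: it
does not depend on $R$, its degree, the period, or $p/q$. It follows that the
Pommerenke--Levin--Yoccoz inequality, summed over all accesses, is an equality
up to an additive error $\BigOh(\nu)$. Further consequences are a Diophantine
condition satisfied by all but finitely many repelling multipliers of any
rational function, and the uniform lower bound $c/q^2$ for the size of the
$p/q$-limb in the family $\lambda z+z^2$.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Historical remarks}

Let $\xi$ be a repelling periodic point of a rational function $R$, with period
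$n$ and multiplier $\lambda$. H.~Poincar\'e \cite{Poincare} showed that the
equation
\begin{equation}\label{eq:poincare}
f(\lambda z)=R^n(f(z)),\qquad f(0)=\xi,
\end{equation}
where $R^n$ is the $n$-th iterate, has a solution that is meromorphic in $\C$
and conformal at $0$. Its growth was determined by G.~Valiron \cite{Valiron}.
Its asymptotic values were related to the dynamics of $R$ in
\cite{DrasinOkuyama,EremenkoLevin}. G.~Derfel, P.~J.~Grabner and F.~Vogl
\cite{DGV} obtained complete asymptotic expansions of $f$ for real polynomials,
under the hypothesis that a basin of attraction contains an angular region with
vertex $\xi$. This leads to the question of when such regions exist, and how
much of the plane they fill.

An upper bound is classical. Suppose that the Julia set is connected, and that
$\xi$ has periodic accesses from the Fatou set with rotation number $p/q$. Under
a Riemann map, each cycle of accesses corresponds to a boundary fixed point of a
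Blaschke product, with some multiplier $\beta_i>1$. The inequality of
Ch.~Pommerenke \cite{Pommerenke}, G.~Levin \cite{Levin} and J.-C.~Yoccoz
\cite{Hubbard}, in the general form due to C.~L.~Petersen \cite{Petersen}, says
that
\begin{equation}\label{eq:PLY}
\sum_i\frac1{\log\beta_i}\le\frac{2\log|\lambda|}{|q\log\lambda-2\pi ip|^2}
\end{equation}
for a suitable branch of the logarithm. Thus wide accesses force $\log\lambda$
into a small disc tangent to the imaginary axis at $2\pi ip/q$.

The present paper proves the converse. The position of the multiplier forces the
accesses to exist, and determines their total width up to a bounded error.

\subsection{Assumptions}\label{sec:assumptions}

Throughout, $R$ is a rational function of degree $d\ge2$ on the Riemann sphere
$\C_\infty$, with Fatou set $\F(R)$ and Julia set $\J(R)$. Its set of critical
values is $V$, and $\nu=\#V$. The point $\xi$ has exact period $n$ and
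multiplier $\lambda$ with $|\lambda|>1$, and $f$ is the solution of
\eqref{eq:poincare}. We fix a branch of $\log\lambda$ and coprime integers $p$
and $q\ge1$, and put
\begin{equation}\label{eq:LambdaM}
\Lambda=q\log\lambda-2\pi ip,\qquad M=\frac{2\pi\log|\lambda|}{|\Lambda|^2}.
\end{equation}
Nothing is assumed about the critical orbits or the connectivity of $\J(R)$.

There is always a fixed point of $R$ outside the cycle of $\xi$. After a
M\"obius conjugation we assume that it is $\infty$. We write $B(z,r)$ for an
open disc and $\D=B(0,1)$. The letters $c$ and $C$ denote positive absolute
constants that may change from line to line, and the constants in $\BigOh$-terms
are absolute. Hyperbolic metrics have curvature $-1$. Our general reference for
complex dynamics is \cite{Milnor}.

\subsection{Spirals and the quotient torus}\label{sec:torus}

The \emph{quotient torus} of the cycle is $\T=\C/(\Z\log\lambda+2\pi i\Z)$. The
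set $\{w\mid f(e^w)\in\F(R)\}$ projects to an open set $\Omega\subset\T$. The
vector $\Lambda$ is primitive in the lattice, and
\begin{equation}\label{eq:lattice}
\Im\frac{k\log\lambda+2\pi il}{\Lambda}=(pk+ql)M\qquad(k,l\in\Z).
\end{equation}
Hence the lines $t\mapsto\Lambda(t+iy)$ project to closed geodesics of $\T$,
indexed by the \emph{height} $y\in\R/M\Z$. Cutting $\T$ along one of them gives
an annulus of modulus $M$. In the plane of $f$, the line of height $y$ becomes
the spiral $\{e^{i\theta+t\Lambda}\mid t\in\R\}$ with $\theta=2\pi y/(qM)$. For
$\lambda>1$ and $\Lambda=\log\lambda\in\R$ these spirals are the rays from the
origin.

Inequality \eqref{eq:PLY} says that the annuli in $\Omega$ have total modulus at
most $M$. We shall show that their total modulus is at least $M-C\nu$.

\subsection{Near-parabolic dynamics and the Mandelbrot set}

A large value of $M$ means that $\xi$ is almost parabolic. The holomorphic index
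formula for $R^{nq}$ produces an attracting or parabolic point as soon as $M$
exceeds a constant multiple of $d^{nq}$. Perturbations of one fixed parabolic
map with $M\to\infty$ were studied by C.~McMullen \cite{McMullen00}, who also
compared cycles of Blaschke products to short geodesics in \cite{McMullen10}. A
version of \eqref{eq:PLY} for parabolic points is given in \cite{BuffEpstein}.
The difficulty in our problem is uniformity in $n$ and $q$, since the degree and
the number of critical values of $R^{nq}$ are unbounded.

This difficulty is already present for the fixed point $0$ of $\lambda z+z^2$.
J.~Milnor \cite{MilnorProblems} conjectured that the $p/q$-limb of the
connectedness locus has diameter $\BigOh(q^{-2})$. A.~Kapiamba \cite{Kapiamba}
proved upper and lower bounds of this order, with constants that depend on the
length of the continued fraction of $p/q$. Bounds that are uniform in the
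rotation number were obtained for \emph{neutral} quadratic polynomials by
D.~Dudko and M.~Lyubich \cite{DudkoLyubich}.

Our proof does not use renormalisation. It relies on an observation from Z.~Ye's
recent proof \cite{Ye} of Sullivan's theorem on wandering domains: removing the
critical values from a punctured sphere increases its hyperbolic area by at most
$2\pi\nu$, however many punctures there are. We apply this to sets of punctures
that are only almost invariant.

\subsection{Contents}

Section~\ref{sec:main} states the main theorem on the behaviour of $f$ along
spirals. In Section~\ref{sec:thin} we study the set on which an iterate of $R$
is close to the identity, and attach certain discs, called boxes, to its
boundary. In Section~\ref{sec:boxes} we show that at most $C\nu$ boxes can have
disjoint orbits. This is the central estimate. The main theorem is deduced from
it in Section~\ref{sec:proof}.

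Section~\ref{sec:applications} contains the consequences for the zeros of $f$
and for multipliers. In particular, we complete \eqref{eq:PLY} to
\begin{equation}\label{eq:twosided}
0\le\frac{2\log|\lambda|}{|q\log\lambda-2\pi ip|^2}
-\sum_i\frac1{\log\beta_i}\le C\nu .
\end{equation}

\section{Relation of the multiplier and the asymptotic values}\label{sec:main}

For an arc $I\subset\R/2\pi\Z$ we consider the spiral sector
\[
W_I=\{e^{i\theta+t\Lambda}\mid\theta\in I,\ t\in\R\}.
\]

\begin{theorem}\label{thm:main}
There is an absolute constant $C_*$ with the following property. Under the
assumptions of Section~\ref{sec:assumptions} there is a set
$E\subset\R/2\pi\Z$, which is a union of at most $2\nu q$ closed arcs
\textup(possibly the whole circle\textup), such that
\begin{equation}\label{eq:main}
|E|\le C_*\,\nu\,\frac{|q\log\lambda-2\pi ip|^2}{\log|\lambda|}
\end{equation}
and the following holds for every complementary arc $I$.
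\begin{description}
\item[A] The set $f(W_I)$ lies in one component of the immediate basin of an
attracting or parabolic periodic point $a_I$, and
\[
\lim_{t\to+\infty}f(e^{i\theta+t\Lambda})=a_I
\]
locally uniformly for $\theta\in I$. In particular, $\xi$ is accessible from
this basin.
\item[B] The point $a_I$ is fixed by $R^{nq}$, with a multiplier $\mu_I$ that
satisfies $|\mu_I-1|\le\frac12$.
\end{description}
\end{theorem}

\begin{remark}
The theorem has content as soon as $M>C_*\nu$, that is, as soon as $\log\lambda$
lies in the disc of radius $\pi/(C_*\nu q^2)$ in the right half-plane that
touches the imaginary axis at $2\pi ip/q$. The constant $C_*$ produced by the
proof is very large.
\end{remark}

\begin{example}
The linear dependence on $\nu$ cannot be improved. Let $R(z)=\lambda z+z^d$ with
$\lambda=d/(d-1)$, and let $\xi=0$ and $\Lambda=\log\lambda\le1/(d-1)$. All
critical points are fixed, so $\nu=d$ and no periodic point has the properties
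in \textbf{A} and \textbf{B}. Thus $E$ is the whole circle, while the right-hand
side of \eqref{eq:main} is at most $2C_*$.
\end{example}

\section{Iterates close to the identity}\label{sec:thin}

In this section and the next, $N\ge1$ is an arbitrary integer. We put
\[
F=R^N,\qquad v(z)=F(z)-z,\qquad\omega=\frac{dz}{v(z)}.
\]
For $z\in\C$ with $v(z)\ne0,\infty$ let
\[
\tau(z)=\sup\bigl\{K>0\bigm||v|\le2|v(z)|\text{ on }B(z,K|v(z)|)\bigr\},
\]
and let $\tau(z)=0$ at all other points. Where $\tau$ is large, $F$ looks like a
translation on a disc that is much larger than its step. By the maximum
principle the sets $\{\tau>K\}$ are open.

\subsection{Local estimates}

\begin{lemma}\label{lem:local}
There is an absolute constant $K_0\ge100$ such that the following holds. Let
$\tau(z)>K\ge K_0$, $B=B(z,K|v(z)|/10)$ and $0\le j\le N$.
\begin{enumerate}
\item On $B$ we have $|v'|\le4/K$, $|v/v(z)-1|\le3/10$ and $\tau\ge K/4$.
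\item The solution $\chi_z$ of $\chi'=v(\chi)$, $\chi(0)=z$ is univalent on
$B(0,K/20)$, with values in $B$. The segment $[z,F(z)]$ has $|\omega|$-length at
most $2$, and $F(z)=\chi_z\bigl(\int_{[z,F(z)]}\omega\bigr)$.
\item At $z$ we have $(R^j)^*\omega=(1+\BigOh(1/K))\,\omega$. Moreover
$c\tau(z)\le\tau(R^j(z))\le C\tau(z)$.
\item The map $R^j$ is injective on the whole set $\{\tau>K_0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cauchy's estimate gives $|v'|\le4/K$ on $B(z,K|v(z)|/2)$, and the Schwarz lemma
gives the bound for $v/v(z)$. For $w\in B$ the disc $B(w,K|v(w)|/4)$ lies in
$B(z,K|v(z)|/2)$, so $|v|\le2|v(w)|$ on it. This proves (1). By (1), the
primitive $w\mapsto\int_z^w\omega$ is univalent on $B$ and its image contains
$B(0,K/20)$. Its inverse is $\chi_z$, which gives (2).

Since $\Re F'>0$ on $B$, the map $F$ is univalent there. The same is then true
of $R^j$, and $R^j\ne\infty$ on $B$ because $\infty$ is fixed. For $w$ in the
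disc $\frac12B$ of half the radius, Koebe's distortion theorem gives
\[
v(R^j(w))=R^j(F(w))-R^j(w)=(R^j)'(w)\,v(w)\,(1+\BigOh(1/K)).
\]
This is the first assertion of (3). Together with Koebe's theorems it also gives
$\tau(R^j(z))\ge cK$, hence $\tau(R^j(z))\ge c\tau(z)$. For the opposite
inequality we may assume that $\tau(R^j(z))$ is large. Then
$\tau(F(z))\ge c\tau(R^j(z))$ by what we have just shown. Since
$|z-F(z)|\le2|v(F(z))|$, part (1) at the point $F(z)$ gives
$\tau(z)\ge\tau(F(z))/4$.

For (4), let $R^j(z)=R^j(z')$ with $\tau(z),\tau(z')>K_0$ and
$|v(z')|\le|v(z)|$. Then $F(z)=F(z')$, so $|z-z'|\le2|v(z)|$. Thus $z'$ lies in
the disc around $z$ on which $F$ is univalent, and $z'=z$.
\end{proof}

We now fix a large absolute constant $T>K_0$ and put
\[
\Theta=\{\tau>T\},\qquad\Theta'=\{\tau>K_0\}.
\]
By Lemma~\ref{lem:local} we can choose $T$ so that for all $z\in\Theta$,
$w\in[z,F(z)]$ and $0\le j\le N$
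\begin{equation}\label{eq:T}
R^j(w)\in\Theta'\qquad\text{and}\qquad
\left|\frac{(R^j)^*\omega}{\omega}(w)-1\right|\le\frac1{1000}.
\end{equation}

For $z\in\Theta$ let $D(z)\in(0,\infty]$ be the largest $r$ such that $\chi_z$ is
holomorphic on $B(0,r)$ with values in $\Theta$. Note that
$\chi_z^*\omega=d\zeta$. We have $D(\chi_z(\zeta))\ge D(z)-|\zeta|$, and it
follows that $D$ is continuous. If $D(z)$ is finite, then by
Lemma~\ref{lem:local}(2) the map $\chi_z$ extends to a neighbourhood of the
closed disc of radius $D(z)$. Some point of its boundary circle is then mapped
outside $\Theta$.

\subsection{Returns}

Let $K\ge100$ be a further absolute constant, to be chosen in
Theorem~\ref{thm:boxes}, and let $D_0=100K$. Suppose that $D(z)\ge D_0$. A
\emph{return} at $z$ is a pair $(j,u)\ne(0,0)$ with $0\le j<N$, $|u|\le D_0/2$
and
\[
R^j(z)=\chi_z(u).
\]
We call $|u|$ its length. The next lemma shows that a short return stays short
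along a path, however long the path is.

\begin{lemma}\label{lem:return}
Let $z(s)$, $0\le s\le1$, be a smooth path in $\Theta$ on which $D\ge D_0$. If
there is a return of length at most $D_0/10$ at $z(0)$, then there is a return of
length at most $D_0/5$ at $z(1)$.
\end{lemma}

\begin{proof}
Let $(j,u(0))$ be the given return. Continue $u(s)$ as a solution of
$R^j(z(s))=\chi_{z(s)}(u(s))$. Then $du=(R^j)^*\omega-\omega$ along the path, so
the continuation is possible as long as $|u(s)|\le D_0/2$. If $j=0$, then $u$ is
constant and we are done.

Let $j\ge1$. Denote by $\alpha_s$ the arc $t\mapsto\chi_{z(s)}(tu(s))$,
$0\le t\le1$, which joins $z(s)$ to $R^j(z(s))$ in $\Theta$. Denote by
$\alpha_s'$ the segment from $z(s)$ to $F(z(s))$. The chain
\[
\Gamma_s=\sum_{k=0}^{N-1}R^k(\alpha_s)-\sum_{k=0}^{j-1}R^k(\alpha_s')
\]
has zero boundary. It varies continuously in $\Theta'$, where $\omega$ is
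holomorphic. Therefore $\int_{\Gamma_s}\omega$ does not depend on $s$. By
\eqref{eq:T},
\[
\left|\frac1N\int_{\Gamma_s}\omega-u(s)\right|\le\frac{|u(s)|}{1000}+3 .
\]
Hence $|u(s)-u(0)|\le D_0/1000+6<D_0/10$, and the continuation reaches $s=1$.
\end{proof}

\subsection{Boxes}

A \emph{box} is a solution $\chi$ of $\chi'=v(\chi)$, holomorphic near the closed
disc $|\zeta|\le K$, with the following two properties.
\begin{itemize}
\item We have $\chi(B(0,K))\subset\Theta$, but $\chi(\zeta_*)\notin\Theta$ for
some $\zeta_*$ with $|\zeta_*|=K$.
\item The maps $R^j\circ\chi$, $0\le j<N$, are univalent on $B(0,K)$ and have
pairwise disjoint images.
\end{itemize}
The union of these $N$ images is the \emph{orbit} of the box.

\begin{lemma}\label{lem:box}
Suppose that $D(z)=D_0$ and that there is no return of length at most $D_0/10$ at
$z$. Then $\zeta\mapsto\chi_z(\zeta_0+\zeta)$ is a box for some $\zeta_0$ with
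$|\zeta_0|=D_0-K$.
\end{lemma}

\begin{proof}
Choose $\zeta_0$ so that $B(\zeta_0,K)$ touches the circle $|\zeta|=D_0$ from the
inside at a point that is mapped outside $\Theta$. Suppose that the second
property of a box fails. By Lemma~\ref{lem:local}(4) we then have
\[
R^j(\chi_z(\zeta))=\chi_z(\zeta'),\qquad\zeta,\zeta'\in B(\zeta_0,K),
\quad0\le j<N,
\]
where $\zeta\ne\zeta'$ if $j=0$.

Move $\zeta$ along the radius to $0$, and continue $\zeta'$ so that this equation
remains true. By \eqref{eq:T} we have $|d\zeta'/d\zeta-1|\le1/1000$. Hence
$|\zeta'-\zeta|$ stays below $2K+D_0/1000<3K$. It follows that $|\zeta'|$
decreases as long as $|\zeta'|>D_0/2$, so $\zeta'$ does not leave $B(0,D_0)$. If
$j=0$, then $\zeta'-\zeta$ is constant and non-zero. At $\zeta=0$ we therefore
obtain a return at $z$ of length less than $3K<D_0/10$, a contradiction.
\end{proof}

\section{The number of boxes}\label{sec:boxes}

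The following theorem can be regarded as a uniform, perturbed form of Fatou's
bound for the number of cycles of parabolic petals.

\begin{theorem}\label{thm:boxes}
There are absolute constants $K$ and $C_1$ such that, for all $R$ and $N$, every
family of boxes with pairwise disjoint orbits has at most $C_1\nu$ members.
\end{theorem}

The idea is to puncture the sphere near the centres of the boxes and their
images. If there are many boxes, then a typical one is not affected by the
critical values, and $F$ is close to the identity up to hyperbolic distance
$c\log K$ from its centre. A typical box also has bounded hyperbolic area, which
forces its boundary point outside $\Theta$ to be much nearer than that.

\begin{proof}
Put $\eps=1/K$. In this proof $c$ and $C$ do not depend on $K$, and $K$ is taken
sufficiently large. Let $\chi_1,\dots,\chi_m$ be boxes with disjoint orbits, and
let $|\zeta_i|=K$ with $\chi_i(\zeta_i)\notin\Theta$. We assume that $m/\nu$ is
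large in terms of $K$ and derive a contradiction.

\smallskip
\emph{Step 1. The punctured spheres.}
The $mN$ maps
\[
\phi(\zeta)=R^j(\chi_i(\zeta_i\zeta)),\qquad1\le i\le m,\quad0\le j<N,
\]
are univalent maps $\D\to\C$ with disjoint images. We call them \emph{cells}. By
Lemma~\ref{lem:local}(2), and because $F$ commutes with $R^j$, every cell
satisfies
\begin{equation}\label{eq:kappa}
F(\phi(\zeta))=\phi(\zeta+\kappa_\phi(\zeta))\qquad(|\zeta|<\tfrac34),
\end{equation}
where $\kappa_\phi$ is holomorphic and $|\kappa_\phi|\le2\eps$.

Let $Z_0$ consist of $\infty$ and the points $\phi(-\frac14)$, $\phi(-\frac13)$
for all cells $\phi$. For $0\le s\le N$ put
\[
Z_s=R^s(Z_0),\qquad X_s=\C_\infty\setminus Z_s,
\]
and let $\rho_s$ be the hyperbolic density of $X_s$. The $mN$ points
$R^s(\phi(0))$ are called the \emph{centres} of $X_s$. By \eqref{eq:kappa}, the
image of each cell contains exactly two points of $Z_s$ and one centre. Their
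coordinates are within $2\eps$ of $-\frac14$, $-\frac13$ and $0$, respectively.
By the Gauss--Bonnet formula, $X_s$ has area less than $4\pi mN$.

Compare $X_s$ with the plane punctured only at the two points in a given cell.
Koebe's distortion theorem gives
\begin{equation}\label{eq:lower}
\rho_s(\phi(\zeta))|\phi'(\zeta)|\ge c\qquad(|\zeta|\le\tfrac34).
\end{equation}
There are no punctures in $\phi(B(0,\frac15))$. So there is an absolute $r_0>0$
such that the hyperbolic discs of radius $r_0$ around the centres are embedded
and pairwise disjoint.

\smallskip
\emph{Step 2. Choice of a cell.}
Let $\rho_s^*$ be the hyperbolic density of $X_s\setminus V$, and let
$\eta_s=\log(\rho_s^*/\rho_s)\ge0$. This function is subharmonic on
$X_s\setminus V$, since $\Delta\eta_s=(\rho_s^*)^2-\rho_s^2$. The Gauss--Bonnet
formula gives
\begin{equation}\label{eq:GB}
\int_{X_s}(e^{2\eta_s}-1)\rho_s^2\,dx\,dy\le2\pi\nu .
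\end{equation}

Let $L$ be the hyperbolic radius of $B(0,1-\eps)\subset\D$, and let
$\mathcal B\subset\D$ be the disc of hyperbolic radius $2L+1$ around $0$. For a
centre $x$ of $X_s$ take a universal covering $\pi\colon\D\to X_s$ with
$\pi(0)=x$, and put
\[
I_s(x)=\int_{\mathcal B}(e^{2\eta_s\circ\pi}-1)\,dA
+\#\bigl(\mathcal B\cap\pi^{-1}(V)\bigr),
\]
where $dA$ is hyperbolic area. The lifts of the centres to $\D$ are
$2r_0$-separated. Hence any point of $X_s$ is joined to the set of centres by at
most $Ce^{2L}$ geodesic arcs of length at most $2L+1$. With \eqref{eq:GB} this
gives
\begin{equation}\label{eq:sumI}
\sum_xI_s(x)\le Ce^{2L}\nu .
\end{equation}
If $I_s(x)<1$, then there is no point of $V$ within distance $2L+1$ of $x$. In
that case the mean value inequality on hyperbolic unit discs gives
\begin{equation}\label{eq:eta}
\eta_s\le C_2I_s(x)\quad\text{within distance $2L$ of $x$},
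\end{equation}
with an absolute constant $C_2\ge1$.

Sum \eqref{eq:sumI} over $1\le s\le N$ and recall that there are $mN$ cells. If
$m/\nu$ is large in terms of $K$, then more than half of the cells satisfy
\begin{equation}\label{eq:good1}
C_2\sum_{s=1}^NI_s(R^s(\phi(0)))\le\log2 .
\end{equation}
Since the cells have disjoint images, at least half of them satisfy
\begin{equation}\label{eq:good2}
\int_{\phi(\D)}\rho_0^2\,dx\,dy\le8\pi .
\end{equation}
From now on $\phi$ is a cell with both properties. We put $x_s=R^s(\phi(0))$, and
let $\pi_0\colon\D\to X_0$ and $\pi_N\colon\D\to X_N$ be universal coverings with
$\pi_0(0)=x_0$ and $\pi_N(0)=x_N$.

\smallskip
\emph{Step 3. Comparison of $X_0$ and $X_N$.}
Fix a smooth function $\psi$ with $\psi=1$ for $|\zeta|\le\frac25$ and $\psi=0$
for $|\zeta|\ge\frac12$. Define $h\colon\C_\infty\to\C_\infty$ to be the identity
outside the images of the cells. In the coordinate of each cell $\phi_1$ let it
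be $\zeta\mapsto\zeta+\psi(\zeta)\kappa_{\phi_1}(\zeta)$. Then $h$ is a
quasiconformal homeomorphism whose Beltrami coefficient is $\BigOh(\eps)$. It
agrees with $F$ on the part $|\zeta|\le\frac25$ of every cell. In particular
$h(X_0)=X_N$ and $h(x_0)=x_N$.

Lift $h$ to $H\colon\D\to\D$ with $\pi_N\circ H=h\circ\pi_0$ and $H(0)=0$. After
composing $\pi_N$ with a rotation we have $H(1)=1$. Then
\begin{equation}\label{eq:H}
|H(w)-w|\le C\eps\qquad(w\in\D).
\end{equation}
Indeed, extend $H$ by reflection, and let $\mu$ be its Beltrami coefficient. If
$\mu\neq0$, consider the solutions of the Beltrami equation with coefficient
$t\mu/\|\mu\|_\infty$ that fix $0,1,\infty$. They depend holomorphically on $t$
and are uniformly bounded on $\D$ for $|t|\le\frac12$ (see \cite{Ahlfors}). The
Schwarz lemma in $t$ gives \eqref{eq:H}. Since $H$ is conformal on a disc of
absolute radius around $0$, we also get $H'(0)=1+\BigOh(\eps)$.

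\smallskip
\emph{Step 4. The map $F$ is close to $h$ on a large set.}
Let $g_N$ be the restriction of $\pi_N$ to $B(0,1-\eps)$. By descending induction
we construct holomorphic maps $g_s\colon B(0,1-\eps)\to X_s$ with $g_s(0)=x_s$,
$R\circ g_{s-1}=g_s$ and
\[
g_s^*\rho_s\le\exp\Bigl(C_2\sum_{t>s}I_t(x_t)\Bigr)\rho_\D\le2\rho_\D .
\]
Suppose that $g_s$ is given. Its image lies within distance $2L$ of $x_s$, so by
\eqref{eq:good1} it avoids $V$. The map
$R\colon R^{-1}(X_s\setminus V)\to X_s\setminus V$ is a covering, so $g_s$ has a
lift $g_{s-1}$ with $g_{s-1}(0)=x_{s-1}$. Since
$R^{-1}(X_s\setminus V)\subset X_{s-1}$, the Schwarz--Pick lemma gives
$g_{s-1}^*\rho_{s-1}\le g_s^*\rho_s^*$. Now \eqref{eq:eta} completes the
induction.

Write $g_0=\pi_0\circ G$ with $G\colon B(0,1-\eps)\to\D$ and $G(0)=0$. Then
\[
F\circ\pi_0\circ G=\pi_N .
\]
Near $0$ we also have $F\circ\pi_0=\pi_N\circ H$. So $G\circ H$ is the identity
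near $0$, and $G'(0)=1+\BigOh(\eps)$.

By the Schwarz lemma, the function $1-G((1-\eps)w)/w$ has non-negative real part
on $\D$. Its value at $0$ is $\BigOh(\eps)$, so its modulus is at most
$C\eps/(1-|w|)$. Consequently
\[
|G(w)-w|\le\frac{C\eps}{1-|w|}\qquad(|w|\le1-2\eps).
\]
Put $\sigma=\eps^{1/10}$. By Rouch\'e's theorem and \eqref{eq:H}, every $w$ with
$|w|\le1-\sigma$ can be written as $G(H(w'))$ with $w'$ close to $w$. More
precisely,
\begin{equation}\label{eq:close}
F(\pi_0(w))=h(\pi_0(w'))\quad\text{for some $w'$ with}\quad
|w'-w|\le C\eps/\sigma .
\end{equation}

\smallskip
\emph{Step 5. The edge of the cell is near its centre.}
Let $\varrho=(\rho_0\circ\phi)|\phi'|$. The function $\varrho^2$ is subharmonic on
$\D\setminus\{-\frac14,-\frac13\}$. Hence for $0\le t<1$
\[
\varrho(t)^2\le\frac C{(1-t)^2}\int_{B(t,(1-t)/8)}\varrho^2\,dx\,dy .
\]
A given point belongs to the disc on the right only for a set of $t$ that has
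bounded measure with respect to $dt/(1-t)$. So \eqref{eq:good2} implies
$\int_0^1(1-t)\varrho(t)^2\,dt\le C$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:ell}
\ell:=\int_0^{1-\eps}\varrho(t)\,dt\le C\sqrt{\log K}.
\end{equation}

Put $z_*=\phi(1-\eps)$. Then $z_*=\pi_0(w_*)$ for a point $w_*$ at hyperbolic
distance at most $\ell$ from $0$, so $1-|w_*|\ge e^{-\ell}$. On a hyperbolic
surface, $\log\sinh$ of the injectivity radius is a $1$-Lipschitz function. Thus
the injectivity radius of $X_0$ at $z_*$ is at least $ce^{-\ell}$, and $\pi_0$ is
univalent on $B(w_*,ce^{-2\ell})\subset\D$. By \eqref{eq:ell} we have
$\sigma e^{2\ell}\to0$ as $K\to\infty$. So for large $K$ the map $\pi_0$ is
univalent on $B(w_*,4\sigma)\subset\D$, and the hyperbolic diameter of this disc
is as small as we wish.

The point $z_*$ lies outside the part $|\zeta|\le\frac34$ of every cell. By
\eqref{eq:lower} it is at distance at least $c$ from the set where $h$ is not the
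identity. Hence $h$ is the identity on $\pi_0(B(w_*,4\sigma))$.

\smallskip
\emph{Step 6. The contradiction.}
Let $r=\sigma|\pi_0'(w_*)|$. By Koebe's theorems, $\pi_0(B(w_*,\sigma))$ contains
$B(z_*,r/4)$, and $|\pi_0'|\le Cr/\sigma$ on $B(w_*,2\sigma)$. So
\eqref{eq:close} yields
\[
|v|\le C\eps\sigma^{-2}r=C\eps^{4/5}r\quad\text{on }B(z_*,r/4).
\]
Then $|v'|\le C\eps^{4/5}$ on $B(z_*,r/8)$, and therefore
$\tau(z_*)\ge cK^{4/5}$.

For some $i$ and $j$ we have $z_*=R^j(z)$ with
$z=\chi_i((1-\eps)\zeta_i)\in\Theta$. Lemma~\ref{lem:local}(3) gives
$\tau(z)\ge cK^{4/5}$. Now $\chi_i(\zeta_i)=\chi_z(\eps\zeta_i)$ and
$|\eps\zeta_i|=1$. So parts (1) and (2) of the same lemma give
$\tau(\chi_i(\zeta_i))\ge cK^{4/5}$. For large $K$ this exceeds $T$, which
contradicts $\chi_i(\zeta_i)\notin\Theta$.
\end{proof}

\section{Asymptotics along spirals}\label{sec:proof}

We now prove Theorem~\ref{thm:main}. We apply the two preceding sections with
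$N=nq$. We may assume that $M$ exceeds a large absolute constant, since otherwise
$E$ can be taken to be the whole circle. Put
\[
\Psi_j(w)=R^j(f(e^{\Lambda w})),\qquad\gamma_y(t)=\Psi_0(t+iy).
\]
Since $e^\Lambda=\lambda^q$, we have $F(\Psi_j(w))=\Psi_j(w+1)$. Moreover
$\gamma_y(t)\to\xi$ as $t\to-\infty$.

Call a height $y$ \emph{good} if $\gamma_y$ lies in $\F(R)$ and converges, as
$t\to+\infty$, to an attracting or parabolic fixed point of $F$ whose multiplier
is within $\frac12$ of $1$. The set of good heights is open, because it suffices
to look at $0\le t\le1$. By \eqref{eq:lattice} it is invariant under translation
by $\pm qM$ and, applying $R^n$, by $pM$. So it is periodic with period $M$.

We shall find at most $2\nu$ open arcs of good heights in $\R/M\Z$ with total
length at least $M-C_*\nu$. The union of the curves $\gamma_y$ over an interval of
good heights is connected, so it lies in one Fatou component.
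Theorem~\ref{thm:main} then follows by putting $\theta=2\pi y/(qM)$.

\subsection{The neighbourhood of the cycle}

\begin{lemma}\label{lem:start}
If $z\ne\xi$ is sufficiently close to $\xi$, then $z\in\Theta$, $D(z)>D_0$, and
there is no return of length at most $D_0/5$ at $z$.
\end{lemma}

\begin{proof}
Since $\log|\lambda|\le|\Lambda|$, we have $|\Lambda|\le2\pi/M$. Thus
$\kappa=v'(\xi)=e^\Lambda-1$ is non-zero and satisfies $|\kappa|\le2|\Lambda|$. It
follows that $\tau\ge cM>T$ in a punctured neighbourhood of $\xi$. As $z\to\xi$,
\[
\frac{\chi_z(u)-\xi}{z-\xi}\to e^{\kappa u}
\]
uniformly for bounded $u$. Hence $D(z)\to\infty$.

Suppose that there are returns of length at most $D_0/5$ at points tending to
$\xi$. Passing to a subsequence, they have the form $(nk,u_m)$ with $k$ fixed,
$0\le k<q$, and $u_m\to u$. If $k=0$, then $|u|\ge1$ by
Lemma~\ref{lem:local}(2). In the limit $\lambda^k=e^{\kappa u}$, so
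$\kappa u=k\log\lambda+2\pi il$ for an integer $l$. Since
$|\kappa u/\Lambda|\le D_0<M$, formula \eqref{eq:lattice} gives $pk+ql=0$. Hence
$k=l=0$ and $u=0$, a contradiction.
\end{proof}

For $0\le y<M$ let $t(y)\in(-\infty,+\infty]$ be maximal such that
$\gamma_y(t)\in\Theta$ and $D(\gamma_y(t))>D_0$ for all $t<t(y)$. This is a lower
semicontinuous function of $y$. Put
\[
\Sigma=\{t+iy\mid0\le y<M,\ t<t(y)\},\qquad Y=\{y\in[0,M)\mid t(y)=+\infty\}.
\]

\begin{lemma}\label{lem:injective}
The map $(j,w)\mapsto\Psi_j(w)$ is injective on $\{0,\dots,N-1\}\times\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{eq:T} all its values lie in $\Theta'$. Let $\Psi_j(w)=\Psi_{j'}(w')$.
Since $\Sigma-1\subset\Sigma$, Lemma~\ref{lem:local}(4) gives
$\Psi_j(w-m)=\Psi_{j'}(w'-m)$ for all integers $m\ge0$. For large $m$ these points
are close to the cycle, and the maps $R^k\circ f$ are injective near $0$.
Therefore $j'-j=nk$ with $|k|<q$, and $\Lambda(w-w')=k\log\lambda+2\pi il$ for an
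integer $l$. Since $|\Im(w-w')|<M$, formula \eqref{eq:lattice} gives $k=l=0$.
\end{proof}

\subsection{Spirals that reach a box}

\begin{lemma}\label{lem:leave}
There is an absolute constant $C_*$ such that $|Y|\ge M-C_*\nu$.
\end{lemma}

\begin{proof}
Let $t(y)<\infty$ and $z_y=\gamma_y(t(y))$. Since $z_y=F(\gamma_y(t(y)-1))$,
Lemma~\ref{lem:local}(2) shows that $z_y\in\Theta$. By continuity $D(z_y)=D_0$.
There is no return of length at most $D_0/10$ at $z_y$. Otherwise
Lemma~\ref{lem:return}, applied backwards along $\gamma_y$, would contradict
Lemma~\ref{lem:start}. So Lemma~\ref{lem:box} provides a box $\chi^y$.

Among these boxes choose a maximal family $\chi_1,\dots,\chi_m$ with disjoint
orbits. By Theorem~\ref{thm:boxes} we have $m\le C_1\nu$. Let $A_i$ be the set of
points that can be joined to $\chi_i(0)$ by a path in $\Theta'$ of
$|\omega|$-length less than $4D_0$, and let $A=\bigcup_iA_i$. On $\Theta'$ we have
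$|d\log v|=|v'||\omega|\le|\omega|$. Writing $v_i=|v(\chi_i(0))|$, we get
\[
|v(z)|\ge e^{-4D_0}v_i,\qquad|z-\chi_i(0)|\le e^{4D_0}v_i\qquad(z\in A_i).
\]
Since $D_0$ is an absolute constant, it follows that
\begin{equation}\label{eq:areaA}
\int_A\frac{dx\,dy}{|v|^2}\le C\nu .
\end{equation}

Let again $t(y)<\infty$. By maximality, $R^a(\chi^y(\zeta))=R^b(\chi_i(\zeta'))$
for some $i$, some $0\le a,b<N$ and some $\zeta,\zeta'\in B(0,K)$. If $a\ge b$,
then $R^{a-b}(\chi^y(\zeta))=\chi_i(\zeta')$ by Lemma~\ref{lem:local}(4). If
$a<b$, then $R^{N+a-b}(\chi^y(\zeta))=F(\chi_i(\zeta'))$. In both cases
\eqref{eq:T} shows that for some $0\le j<N$ the point $R^j(z_y)$ is joined to
$\chi_i(0)$ by a path in $\Theta'$ of $|\omega|$-length at most
$2D_0+K+2\le3D_0$.

The arc $\Psi_j(t+iy)$, $t(y)-1\le t\le t(y)$, lies in $\Theta'$ and ends at
$R^j(z_y)$. It joins a point to its image under $F$, so its $|\omega|$-length is
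at least $\frac12$. Its last part of length $\frac12$ lies in $A$. By the
Cauchy--Schwarz inequality,
\[
\sum_{j=0}^{N-1}\int_{t(y)-1}^{t(y)}\mathbf 1_A(\Psi_j(t+iy))
\frac{|\Psi_j'(t+iy)|^2}{|v(\Psi_j(t+iy))|^2}\,dt\ge\frac14 .
\]
Integrate this over $y\in[0,M)\setminus Y$. By Lemma~\ref{lem:injective}, the
integral of the left-hand side is at most the integral in \eqref{eq:areaA}.
\end{proof}

\subsection{Spirals that do not reach a box}

The area estimate in the next proof is the one from \cite{Ye}. It was applied to
wandering subsets of Julia sets by W.~R.~Lim \cite{Lim}.

\begin{lemma}\label{lem:stay}
Every $y\in Y$ that is a Lebesgue density point of $Y$ is good.
\end{lemma}

\begin{proof}
Suppose that $x=\gamma_y(t_0)\in\J(R)$. After subtracting a large integer from
$t_0$, the map $\Psi_0$ is conformal near $t_0+iy$. Then $x$ is a density point of
\[
Q=\Psi_0\bigl(\{t+iy'\mid|t-t_0|<\tfrac12,\ y'\in Y\}\bigr).
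\]
By Lemma~\ref{lem:injective}, the sets $R^k(Q)$, $k\ge0$, are pairwise disjoint,
and $R$ is injective on their union $Q^*$.

For a finite set $Z$ with at least three points, let $m_Z$ denote the hyperbolic
area measure of $\C_\infty\setminus Z$. If $R(Z)\subset Z$, then the Schwarz--Pick
lemma and the Gauss--Bonnet formula give
\[
m_Z(Q^*)\le m_{R^{-1}(Z\cup V)}(Q^*)=m_{Z\cup V}(R(Q^*))
\le m_Z(R(Q^*))+2\pi\nu .
\]
All terms are finite, and $R(Q^*)=Q^*\setminus Q$. Hence $m_Z(Q)\le2\pi\nu$.

Let $Z$ run through an increasing sequence of finite unions of repelling cycles
whose union is dense in $\J(R)$. Since $\J(R)$ is perfect, there are
$x_k\in\J(R)$ with $0<r_k=|x_k-x|\to0$ such that the annuli $r_k/2<|z-x|<r_k$ are
disjoint. Fix another point $x'\in\J(R)$. The limit of the hyperbolic densities is
at least the density of $\C_\infty\setminus\{x,x_k,x'\}$. For large $k$ this is at
least $c/r_k$ on the $k$-th annulus, and half of that annulus belongs to $Q$. By
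monotone convergence $m_Z(Q)\to\infty$, a contradiction.

So $\gamma_y$ lies in a Fatou component $U$, and $F(U)=U$. The component $U$
contains a backward orbit that tends to $\xi\in\J(R)$, so it is not a rotation
domain. Hence $\gamma_y(t)$ converges to an attracting or parabolic fixed point
$a$ of $F$. Along $\gamma_y$ we have $|F'-1|\le4/T$. The multiplier at $a$ is the
limit of $F'$ along $\gamma_y$, or its reciprocal if $a=\infty$. In both cases it
is within $\frac12$ of $1$.
\end{proof}

\subsection{The number of sectors}\label{sec:sectors}

Let $\mathcal A$ be the set of points whose orbits converge to a parabolic cycle,
or to an attracting cycle with non-zero multiplier, without landing on it. We
recall some standard facts (see \cite{McMullenSullivan} and
\cite[\S\S8, 10]{Milnor}). The space $S$ of grand orbits in $\mathcal A$ is a
finite union of tori and cylinders, described by the Koenigs and Fatou
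coordinates. The projection $\Pi\colon\mathcal A\to S$ is a holomorphic covering
over the complement of $V_S=\Pi(V\cap\mathcal A)$. Every component of $S$ meets
$V_S$.

For a good height $y\in Y$, the curve $c_y=\Pi\circ\gamma_y$ is a closed curve
$\R/\Z\to S$. It is not null-homotopic, since it is not closed in the Koenigs or
Fatou coordinate. By Lemma~\ref{lem:injective} these curves are simple and
pairwise disjoint. We discard the at most $\nu$ curves that meet $V_S$. Disjoint
essential simple curves in a torus or a cylinder are parallel. So the remaining
curves fall into at most $2\nu$ isotopy classes in $S\setminus V_S$.

\begin{lemma}\label{lem:sectors}
If $c_y$ and $c_{y'}$ are isotopic in $S\setminus V_S$, then $y$ and $y'$ lie in
the same component of the set of good heights in $\R/M\Z$.
\end{lemma}

\begin{proof}
Lift the isotopy to curves $\tilde c_s\colon\R\to\mathcal A$, $0\le s\le1$, with
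$\tilde c_0=\gamma_y$. Uniqueness of lifts gives
$F(\tilde c_s(t))=\tilde c_s(t+1)$. The arcs $s\mapsto\tilde c_s(t)$ have bounded
hyperbolic length in $\mathcal A\setminus\Pi^{-1}(V_S)$, hence in the Fatou set.
Since $\xi\in\J(R)$, it follows that $\tilde c_s(t)\to\xi$ as $t\to-\infty$,
uniformly in $s$. Through the local inverse of $f$, the curves $\tilde c_s$
therefore define a homotopy of closed curves in $\Omega\subset\T$. It starts at
the geodesic of height $y$.

The curves $\tilde c_1$ and $\gamma_{y'}$ have the same projection to $S$. By
uniqueness of lifts, $F^l\circ\tilde c_1$ and $R^k\circ\gamma_{y'}$ coincide up to
parametrisation for some $k,l\ge0$. But $F^l\circ\tilde c_1$ is a
reparametrisation of $\tilde c_1$. So the homotopy ends at the geodesic of height
$y'$. Its image then covers one of the two annuli of $\T$ bounded by these
geodesics. This annulus lies in $\Omega$ together with its boundary, so all its
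heights are good.
\end{proof}

By Lemmas~\ref{lem:stay} and~\ref{lem:sectors}, almost all of $Y$ is contained in
at most $2\nu$ arcs of good heights. By Lemma~\ref{lem:leave} their total length
is at least $M-C_*\nu$. This proves Theorem~\ref{thm:main}.\qed

\section{Zeros of the Poincar\'e function and inequalities for multipliers}
\label{sec:applications}

\subsection{Angular distribution of zeros}

In \cite[Section~3]{DGV} the angular regions that contain zeros of $f$ are
characterised in terms of the Julia set. Theorem~\ref{thm:main}, applied with
$\Lambda=\log\lambda$, bounds them in terms of the multiplier.

\begin{corollary}
Let $\lambda>1$ be real. There are at most $2\nu$ closed angular regions, of total
opening at most $C_*\nu\log\lambda$, that contain all solutions of $f(z)=a$ for
all $a\in\J(R)$. In each complementary angular region, $f$ tends to an attracting
or parabolic periodic point along every ray.
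\end{corollary}

\subsection{The two-sided inequality}

\begin{theorem}\label{thm:twosided}
Let $m(\Lambda)$ be the modulus of the family of closed curves in $\Omega$ whose
homotopy class in $\T$ is $\Lambda$. Then
\begin{equation}\label{eq:modulus}
M-C_*\nu\le m(\Lambda)\le M .
\end{equation}
If $\J(R)$ is connected, then \eqref{eq:twosided} holds with $C=C_*/\pi$. Here the
sum, which may be empty, extends over the cycles of periodic accesses to $\xi$ of
class $\Lambda$.
\end{theorem}

\begin{proof}
The family of all curves of class $\Lambda$ in $\T$ has modulus $M$. The modulus
of the family of geodesics of good height equals the measure of the set of these
heights. This gives \eqref{eq:modulus}.

Let $\J(R)$ be connected. A cycle of accesses of class $\Lambda$ is a component of
$\Omega$ that contains a curve of this class. It has the form $W/\lambda^q$, where
$W$ is a component of $f^{-1}(U)$ and $U$ is a simply connected attracting or
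parabolic component fixed by $R^{nq}$. A Riemann map conjugates $R^{nq}|_U$ to a
finite Blaschke product. By \cite{Petersen,Pommerenke}, the access corresponds to
a repelling fixed point $b$ of this product on the unit circle, with multiplier
$\beta>1$.

The linearising coordinate at $b$ identifies the backward orbits in $\D$ that
converge to $b$ with a half-plane. The domain $W$ parametrises the same backward
orbits. Indeed, the backward iterates of a path in $W$, or in the half-plane, have
bounded hyperbolic length in $U$, so its two ends have the same limits. Thus
$W/\lambda^q$ is an annulus of modulus $\pi/\log\beta$. Hence
$m(\Lambda)=\sum_i\pi/\log\beta_i$, and \eqref{eq:twosided} follows from
\eqref{eq:modulus}.
\end{proof}

\subsection{A Diophantine condition}

\begin{corollary}\label{cor:diophantine}
Let $R$ be a rational function of degree at least $2$. For all but finitely many
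repelling cycles of $R$, the multiplier satisfies
\begin{equation}\label{eq:diophantine}
\left|\log\lambda-2\pi i\frac pq\right|\ge
\frac1q\sqrt{\frac{2\pi\log|\lambda|}{C_*\nu}}
\qquad\text{for all rational numbers }\frac pq .
\end{equation}
If $R$ has no parabolic cycle and no attracting cycle with non-zero multiplier,
then there are no exceptions.
\end{corollary}

\begin{proof}
If \eqref{eq:diophantine} fails, then $M>C_*\nu$. By Lemmas~\ref{lem:leave}
and~\ref{lem:stay} there is a good height $y\in Y$. This proves the second
assertion.

For the first, it suffices to bound $N=nq$ in terms of $R$. There are only
finitely many attracting and parabolic cycles. If $\gamma_y$ tends to an
attracting cycle of period $k$ and multiplier $\mu$, then
$|\mu|^{N/k}\ge\frac12$, which bounds $N$. Otherwise $\gamma_y$ enters a cycle of
parabolic petals, of period $k$ say. The curve $c_y$ of
Section~\ref{sec:sectors} then winds $N/k$ times around a cylinder. Since it is
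simple, $N=k$.
\end{proof}

\begin{remark}
In particular, with the same finitely many exceptions, every repelling cycle with
a real multiplier satisfies $|\lambda|\ge1+c/\nu$. This can be compared with the
theorem of M.~Martens, W.~de Melo and S.~van Strien \cite{MMS} that the cycles of
large period of a smooth interval map with non-flat critical points are uniformly
repelling. Here the map need not be real, and the bound depends only on the number
of critical values.
\end{remark}

\subsection{Polynomials}

\begin{corollary}\label{cor:rays}
Let $R$ be a polynomial and let $M>C_*\nu$. Then $R$ has a finite attracting or
parabolic cycle whose period divides $nq$. If $\J(R)$ is connected, then the
external rays that land at $\xi$ have rotation number $p/q$.
\end{corollary}

\begin{proof}
The point $a_I$ of Theorem~\ref{thm:main} is not super-attracting, so it is
finite. Let $\J(R)$ be connected. Then at least one external ray lands at $\xi$,
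and all such rays are periodic \cite[\S18]{Milnor}. Each of them projects to an
essential simple closed curve in $\T$. This curve is disjoint from the geodesics
of good height, because they belong to a different basin. So its class is
$\Lambda$.
\end{proof}

\begin{corollary}\label{cor:limbs}
There is an absolute constant $r>0$ such that, for every reduced fraction $p/q$,
the set
\[
\left\{\lambda=e^{2\pi ip/q+w}\Bigm|\ |w-r/q^2|<r/q^2\right\}
\]
lies in one hyperbolic component of the $p/q$-limb of the family
$\lambda z+z^2$. In particular, this limb has diameter at least $c/q^2$.
\end{corollary}

\begin{proof}
Here $\nu=2$, and on the given set $M>\pi/r$. Take $r=\pi/(2C_*)$. By
Corollary~\ref{cor:rays}, each of these polynomials has a finite attracting or
parabolic cycle. So its Julia set is connected, and the rays at $0$ have rotation
number $p/q$. Parabolic parameters lie on the boundary of the connectedness locus,
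so they do not occur in this open set. Since the set is connected, it lies in one
hyperbolic component.
\end{proof}

\begin{remark}
Corollary~\ref{cor:limbs} removes the dependence on the continued fraction from
the lower bound in \cite{Kapiamba}. It shows that the order $q^{-2}$ in Milnor's
conjecture cannot be improved along any sequence of limbs. The conjectured upper
bound does not follow from the results of this paper.
\end{remark}

\end{document}
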